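\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Gk}{\Gamma_k^+}
\newcommand{\Gkc}{\overline{\Gamma}{}_k^+}
\newcommand{\Wb}{\overline{W}}
\newcommand{\dimH}{\dim_{\mathcal H}}

\title[The singular set in the $\sigma_k$-Yamabe-type problem]{The singular set of viscosity solutions of the $\sigma_k$-Yamabe-type problem for $2\le k\le n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

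\begin{document}

\begin{abstract}
We consider the $\sigma_k$-Yamabe equation in the negative cone on an arbitrary Riemannian manifold of dimension $n\ge3$, for any $2\le k\le n$. We show that every continuous viscosity solution is locally Lipschitz, and is smooth outside a closed set of Hausdorff dimension at most $n-\frac23$. The singular set was previously known to have measure zero, and only when $k>n/2$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the set on which a weak solution of a conformally invariant equation can fail to be smooth. We begin with the notation. Let $(M,g)$ be a smooth Riemannian manifold of dimension $n\ge3$, with Schouten tensor
\[
A_g=\frac1{n-2}\Bigl(\mathrm{Ric}_g-\frac{\mathrm{Sc}_g}{2(n-1)}\,g\Bigr).
\]
For a function $u$ we write $g_u=e^{2u}g$ and
\[
W[u]:=-A_{g_u}=\nabla^2u-du\otimes du+\tfrac12|du|_g^2\,g-A_g .
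\]
Denote by $\sigma_j$ the $j$-th elementary symmetric function on $\R^n$, with $\sigma_0=1$, and put $\Gk=\{\sigma_1>0,\dots,\sigma_k>0\}$. Given $0<R\in C^\infty(M)$, the $\sigma_k$-Yamabe-type problem in the negative cone is
\begin{equation}\label{eq}
\sigma_k\bigl(\lambda(-g_w^{-1}A_{g_w})\bigr)=R,\qquad \lambda(-g_w^{-1}A_{g_w})\in\Gk ,
\end{equation}
where $\lambda(\cdot)$ is the vector of eigenvalues. We always assume $2\le k\le n$. In this range \eqref{eq} need not have classical solutions, and one works with the following notion.

\begin{definition}[\cite{LNW}]\label{defvisc}
For $\varphi\in C^2$ write $\lambda_\varphi=\lambda(-g_\varphi^{-1}A_{g_\varphi})$. A function $w\in C(M)$ is a \emph{viscosity subsolution} of \eqref{eq} if $\lambda_\varphi\in\Gk$ and $\sigma_k(\lambda_\varphi)\ge R$ at every point where some $\varphi\in C^2$ touches $w$ from above. It is a \emph{viscosity supersolution} if $\lambda_\varphi\notin\Gk$ or $\sigma_k(\lambda_\varphi)\le R$ at every point where some $\varphi\in C^2$ touches $w$ from below. A \emph{viscosity solution} has both properties.
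\end{definition}

The \emph{singular set} $S$ of a viscosity solution $w$ is the complement of the largest open set on which $w$ is $C^\infty$. In particular $S$ is closed.

\subsection{Regularity of General Viscosity Solutions}

The starting point is the following theorem of J.~Wu.

\begin{theorem}[{\cite[Theorem 1.2]{Wu}}]\label{thmWu}
Let $w$ be a locally Lipschitz viscosity solution of \eqref{eq}. If $k=n$, or if $g$ is conformally flat and $k>n/2$, then $S$ has measure zero.
\end{theorem}

Our main result removes the assumptions on $k$, on $g$ and on $w$. It also replaces measure zero by a codimension bound that depends on neither $n$ nor $k$.

\begin{theorem}\label{main}
Let $(M,g)$ be a Riemannian manifold of dimension $n\ge3$, let $2\le k\le n$ and $0<R\in C^\infty(M)$, and let $w\in C(M)$ be a viscosity solution of \eqref{eq}. Then:
\begin{enumerate}
\item $w$ is locally Lipschitz, its distributional Hessian is a Radon measure, and $w$ is differentiable outside a set of $\sigma$-finite $\mathcal H^{n-1}$ measure;
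\item $w\in C^\infty(M\setminus S)$, where the closed set $S$ satisfies
\[
\dimH S\le n-\tfrac23 .
\]
\end{enumerate}
\end{theorem}

The solutions on annuli studied by Li and Nguyen \cite{LN} fail to be differentiable along a sphere. So the exponent $n-1$ in (1) is optimal, and the bound in (2) cannot be lowered below $n-1$. We know of no earlier bound $\dimH S<n$ for general solutions of \eqref{eq}, even for $k=n$ on a Euclidean domain.

Let us outline the proof. By \cite[Theorem 5.1]{Wu}, which rests on Savin's theorem \cite{Savin}, $w$ is smooth near every point at which it has a second-order Taylor expansion. A scale-invariant Lipschitz estimate shows that this holds almost everywhere. To go further, we average the measure $W[w]$ over balls of radius $r$. By concavity, $\sigma_k^{1/k}$ of the average is at least the value prescribed by the equation, up to $O(r)$. We call the surplus the \emph{excess}. We then prove three facts.
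\begin{itemize}
\item A point at which the excess decays like a positive power of $r$ is regular (Proposition \ref{criterion}).
\item Let $0<\alpha\le\frac12$. Near the points at which the oscillation of $Dw$ decays like $r^\alpha$, the integral of the excess is $O(r^{2\alpha-\delta})$ for every $\delta>0$ (Proposition \ref{integral}). Hence the singular points of this kind form a set of dimension at most $n-2\alpha$.
\item The remaining points form a set of dimension at most $n-1+\alpha$.
\end{itemize}
The two bounds agree when $\alpha=\frac13$. The second fact is the main one. The difficulty is that mollification does not preserve the cone condition in \eqref{eq}, and the loss is of order one near a jump of $Dw$. We therefore integrate only over a nested family of sets that avoid large jumps. These sets are defined by the mollifications themselves, so that the boundary terms at one scale are controlled by the excess at coarser scales.

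\subsection{Regularity of the Known Viscosity Solutions}

The $\sigma_k$-Loewner--Nirenberg problem asks for a solution of \eqref{eq} with $R=1$, in the interior of a compact manifold with boundary, that tends to $+\infty$ at the boundary. Theorem \ref{main} applies regardless of how a solution is constructed.

\begin{corollary}\label{cor}
Each of the following viscosity solutions is smooth outside a relatively closed set of Hausdorff dimension at most $n-\frac23$:
\begin{enumerate}
\item the solution of the $\sigma_k$-Loewner--Nirenberg problem on a smooth bounded domain in $\R^n$, for $2\le k\le n$ \cite{GLN};
\item the solutions of that problem on compact Riemannian manifolds with boundary obtained in \cite{DN1,DN2}, in particular for $2\le k\le n/2$;
\item the solution of \eqref{eq} obtained in \cite{LN} on a closed manifold with $\lambda(-g^{-1}A_g)\in\Gk$, for $2\le k\le n$.
\end{enumerate}
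\end{corollary}

This settles two questions from \cite[Section 1.3]{Wu}. Singular sets of positive measure do not occur for $k\le n/2$. The solutions of \cite{DN1} are twice differentiable almost everywhere, with no condition on the background metric.

Part of the argument also covers the equation of Krylov type
\begin{equation}\label{krylov}
\frac{\sigma_k}{\sigma_{k-1}}(\lambda)-\sum_{l=0}^{k-2}\beta_l\,\frac{\sigma_l}{\sigma_{k-1}}(\lambda)=-\beta,\qquad \lambda=\lambda(-g_w^{-1}A_{g_w})\in\Gamma_{k-1}^+,
\end{equation}
where $\beta,\beta_l\in C^\infty(M)$ and $\beta_l>0$. Viscosity solutions are defined as in Definition \ref{defvisc}, using the cone $\Gamma_{k-1}^+$ and the two sides of \eqref{krylov}.

\begin{theorem}\label{mainkrylov}
Let $2\le k\le n$ and let $w\in C(M)$ be a viscosity solution of \eqref{krylov}. Then $w$ is locally Lipschitz and has a second-order Taylor expansion at almost every point. Suppose that $w$ is also a viscosity subsolution of $\sigma_{k-1}(\lambda)=c$, $\lambda\in\Gamma_{k-1}^+$, for some $c>0$. Then $w$ is smooth outside a closed set of measure zero.
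\end{theorem}

The solutions given by \cite[Theorem 6.3]{Wu} have this subsolution property. Thus the hypothesis $k-1>n/2$ in \cite[Theorem 1.6]{Wu} is not needed for their partial regularity.

\subsection{Further Questions}

We do not obtain the bound $\dimH S\le n-1$, and we do not know whether it holds. The exponent $\frac13$ at which our argument stops is natural for the equation. If $k=2$, $R=1$, $g$ is Euclidean and $w=w(x_1)$, then \eqref{eq} becomes
\[
\tfrac{n-1}{2}(w')^2w''+\tfrac{(n-1)(n-4)}{8}(w')^4=e^{4w},
\]
and $w'$ behaves like a cube root near its zero. To improve on $n-\frac23$, one would have to use the equation at points where $Dw$ is rougher than this. There we use only that $D^2w$ is a measure. It would also be interesting to have a dimension bound for \eqref{krylov}.

The paper is organized as follows. Section \ref{secknown} reviews related work, and Section \ref{sectools} collects the tools. Section \ref{seclip} contains the Lipschitz estimate and almost everywhere twice differentiability. Section \ref{seclocal} introduces the excess and proves the regularity criterion. In Section \ref{secdim} we estimate the excess and prove Theorem \ref{main}. Section \ref{seckrylov} treats \eqref{krylov}.

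\section{Overview of Related Results}\label{secknown}

\subsection{The Negative Cone Case}

Gursky and Viaclovsky \cite{GV} prove $C^0$ and $C^1$ estimates for \eqref{eq} on closed manifolds. Local gradient estimates for classical solutions are studied by Chu, Li and Li \cite{CLL}. Local $C^2$ estimates fail; see Sheng, Trudinger and Wang \cite{STW}. On Euclidean domains, comparison principles, Lipschitz regularity, existence and uniqueness of viscosity solutions are due to Li, Nguyen and Wang \cite{LNW} and to Gonz\'alez, Li and Nguyen \cite{GLN}. For existence on manifolds see \cite{LN,DN1,DN2}.

For the Loewner--Nirenberg problem on a smooth Euclidean domain, Li, Nguyen and Xiong \cite{LNX} prove smoothness near the boundary. They also prove non-differentiability when the boundary is disconnected. W.~Wu and Zhou \cite{WZ} prove interior smoothness on convex domains. Duncan and Nguyen \cite{DN3} study solutions whose singular set is assumed to be a smooth hypersurface. On the size of $S$ in general, the best results known to us are Theorem \ref{thmWu} and \cite[Theorem 1.5]{Wu}. The latter gives measure zero for the solution in Corollary \ref{cor}(3) when $k>n/2$.

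\subsection{Hessian and Monge--Amp\`ere Equations}

Chaudhuri and Trudinger \cite{CT} prove an Alexandrov theorem for $k$-convex functions with $k>n/2$. Shankar and Yuan \cite{SY} observe that, for solutions of $\sigma_k(D^2u)=1$, a gradient estimate can replace the condition $k>n/2$; see also \cite{Fan}. Lemmas \ref{oscillation} and \ref{alexandrov} below follow their idea.

Mooney \cite{Mooney} shows that the singular set of a solution of $\det D^2u=1$ is $\mathcal H^{n-1}$-null. Hu \cite{Hu} obtains the sharp codimension-one bound for convex solutions of the $k$-Hessian equation. For optimal transport with quadratic cost, the bound $n-1$ is proved in \cite{CLLLW}. In these problems a Pogorelov estimate is available. Equation \eqref{eq} is closer to optimal transport with a general cost, where De Philippis and Figalli \cite{DF} prove that the singular set has measure zero.

The work closest in method to Section \ref{secdim} is that of Lyu \cite{Lyu}. He proves $W^{2,1}$ regularity for the Euclidean $k$-Hessian equation by comparing a solution with its mollifications through mixed Hessian measures. In that setting mollification preserves the cone condition.

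\section{Set Up and Tools}\label{sectools}

For a symmetric $2$-tensor $N$, the expressions $\sigma_j(N)$ and $N\in\Gk$ refer to the eigenvalues relative to $g$, unless another metric is named. For a symmetric matrix they refer to the usual eigenvalues. We write $N:N'=\tr(NN')$ and $F=\sigma_k^{1/k}$. The Newton tensor $T_{j-1}(N)$ is the derivative of $\sigma_j$ at $N$. With
\[
f:=Re^{2kw},
\]
Definition \ref{defvisc} compares $\sigma_k(W[\varphi])$ with $f$ at the touching point. The transformation law of the Schouten tensor gives, for $h=g_u$,
\begin{equation}\label{conf}
W[u+\psi]=W[u]+\nabla_h^2\psi-d\psi\otimes d\psi+\tfrac12|d\psi|_g^2\,g .
\end{equation}
In a coordinate chart we put $E=(g_{ij})^{-1/2}$ and write
\[
W[u]=D^2u+Q(x,Du),
\]
where $Q$ is smooth and is a quadratic polynomial in its second variable. The eigenvalues of $N$ relative to $g$ are those of the matrix $ENE$.

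Our theorems are local. Multiplying $g$ by a constant, or adding a constant to $w$, only multiplies $R$ by a constant. We may therefore work in a fixed chart containing $\overline B_5$, in which
\begin{equation}\label{normalize}
|\xi|\le|\xi|_g\le2|\xi|,\qquad w\ge0 .
\end{equation}
Here $B_r(x)$ is a coordinate ball and $B_r=B_r(0)$. Centers $x$ lie in $B_4$, and radii $r$ are smaller than a fixed small number $r_*$. Constants $C,c>0$ and implied constants may depend on $n,k,g,R$ and the chart. They may also depend on $\|w\|_{C^{0,1}(\overline B_5)}$, once this is known to be finite. They never depend on centers or radii.

\subsection{Algebraic Facts}

We recall some standard properties \cite{Garding,CNS}. The symmetric matrices in $\Gk$ form an open convex cone that is invariant under orthogonal conjugation and contains the positive definite matrices. Let $N\in\Gk$, $N'\in\Gkc$ and $1\le j\le k$. Then $T_{j-1}(N)$ is positive definite with trace $(n-j+1)\sigma_{j-1}(N)$, we have $T_{j-1}(N):N=j\sigma_j(N)$, and
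\begin{gather}
T_{j-1}(N):N'\ge j\,\sigma_j(N)^{1-1/j}\sigma_j(N')^{1/j},\label{garding}\\
\sigma_j^{1/j}(N+N')\ge\sigma_j^{1/j}(N)+\sigma_j^{1/j}(N').\label{superadd}
\end{gather}
Since $\frac{d}{dt}T_{k-1}(N+tI)=(n-k+1)T_{k-2}(N+tI)$, \eqref{garding} implies
\begin{equation}\label{monotone}
T_{k-1}(N):N'\le T_{k-1}(N+tI):N'\qquad(t\ge0).
\end{equation}
Since $k\ge2$ and $2\sigma_2(N')=(\tr N')^2-|N'|^2$, we also have
\begin{equation}\label{trace}
|N'|\le\tr N'\qquad(N'\in\Gkc).
\end{equation}

If $N$ has eigenvalues $\lambda_i$, put $\Pi_l(N)=\sum_{j=0}^l\sigma_j(|\lambda_1|,\dots,|\lambda_n|)$.

\begin{lemma}\label{minors}
If $N\in\Gk$ and $l\le k-1$, then $\Pi_l(N)\le C(n)\sum_{j=0}^l\sigma_j(N)$.
\end{lemma}

\begin{proof}
Let $\lambda_1\ge\dots\ge\lambda_n$ and $1\le j\le k-1$. Deleting one entry maps $\Gamma_{i+1}^+$ into $\Gamma_i^+$, by the positivity of the Newton tensors. Hence
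\[
\sigma_j(\lambda)\ge\lambda_1\sigma_{j-1}(\lambda_2,\dots,\lambda_n)\ge\dots\ge\lambda_1\cdots\lambda_j,
\]
and $\lambda_{j+1}+\dots+\lambda_n>0$. The latter gives $|\lambda_i|\le n\lambda_j$ for $i\ge j$. So any product of $j$ of the $|\lambda_i|$ with distinct indices is at most $n^j\sigma_j(\lambda)$.
\end{proof}

The next lemma quantifies the strict concavity of $F$. Its constants do not degenerate as $P/|P|$ approaches $\partial\Gk$.

\begin{lemma}\label{strict}
Let $P,N\in\Gk$ with $\sigma_k(N)\ge\sigma_k(P)$, and put
\[
\theta=\frac{T_{k-1}(P):N}{k\sigma_k(P)}-1 .
\]
Then $\theta\ge0$ and $|N-P|\le(2\sqrt{k\theta}+k\theta)\tr P$.
\end{lemma}

\begin{proof}
By \cite{Garding}, for every symmetric $X$ we have $\sigma_k(X+sP)=\sigma_k(P)\prod_{i=1}^k(s+t_i(X))$ with real $t_i(X)$. Moreover $X\in\Gk$ exactly when all $t_i(X)>0$, and $X\in\Gkc$ exactly when all $t_i(X)\ge0$. The numbers $t_i=t_i(N)$ satisfy $\sum t_i=k(1+\theta)$ and $\prod t_i\ge1$. Since $\log t\le2(\sqrt t-1)$,
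\[
\sum_i(\sqrt{t_i}-1)^2\le\sum_i(t_i-1-\log t_i)\le k\theta .
\]
Thus $|t_i-1|\le\delta:=2\sqrt{k\theta}+k\theta$. It follows that $X_\pm=\delta P\pm(N-P)$ both lie in $\Gkc$. By \eqref{trace}, $2|N-P|\le|X_+|+|X_-|\le2\delta\tr P$.
\end{proof}

\subsection{The Divergence of the Newton Tensors}

On a locally conformally flat manifold, the Newton tensors of the Schouten tensor are divergence free \cite{V}. In general we have the following substitute, in which all derivatives, norms and eigenvalues are taken with respect to $h$.

\begin{lemma}\label{div}
Let $0\le l\le n-1$ and $K>0$. Assume one of the following, with all objects smooth.
\begin{enumerate}
\item[(a)] $N=\nabla^2v+\chi$ for a metric $h$, a function $v$ and a symmetric tensor $\chi$, and $|\mathrm{Rm}_h|$, $|\nabla\mathrm{Rm}_h|$, $|\nabla v|$, $|\chi|$, $|\nabla\chi|$, $|\nabla^2\chi|$ are at most $K$.
\item[(b)] $h=g_u$ and $N=W[u]+\kappa h$ with $\kappa$ constant, and $|u|$, $|\nabla u|$, $|\kappa|$ are at most $K$.
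\end{enumerate}
Then
\[
|\nabla_iT_l(N)^{ij}|+|\nabla_j\nabla_iT_l(N)^{ij}|\le C(K)\,\Pi_l(N).
\]
\end{lemma}

\begin{proof}
Put $\mathcal C_{abc}=\nabla_aN_{bc}-\nabla_bN_{ac}$. We claim that
\begin{equation}\label{cotton}
|\mathcal C|\le C,\qquad\nabla_j\mathcal C_{abc}=\Theta_{abc}{}^pN_{pj}+O(1),\qquad|\Theta|\le C .
\end{equation}
In case (a), the Ricci identity expresses $\mathcal C$ as a contraction of $\mathrm{Rm}_h$ with $dv$, plus first derivatives of $\chi$. Since $\nabla_j\nabla_pv=N_{pj}+O(1)$, the claim follows. In case (b), $-\mathcal C$ is the Cotton tensor of $h$. This is the Cotton tensor of $g$ plus a contraction of the Weyl tensor of $g$ with $du$. The connections of $g$ and $h$ differ by a bounded tensor, and $\nabla_j\nabla_pu=N_{pj}+O(1)$. So \eqref{cotton} holds again.

The case $l=0$ is trivial. For $l\ge1$ we have, in an orthonormal frame,
\[
T_l^{ij}=\frac1{l!}\delta^{i\,i_1\dots i_l}_{j\,j_1\dots j_l}N_{i_1j_1}\cdots N_{i_lj_l},\qquad
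\nabla_iT_l^{ij}=\frac1{2(l-1)!}\delta^{i\,i_1\dots i_l}_{j\,j_1\dots j_l}\,\mathcal C_{ii_1j_1}N_{i_2j_2}\cdots N_{i_lj_l}.
\]
Apply $\nabla_j$ to the second formula. When the derivative falls on $N_{i_aj_a}$, antisymmetry in $j,j_a$ replaces that factor by $\frac12\mathcal C_{jj_ai_a}$. When it falls on $\mathcal C$, we use \eqref{cotton}. Now diagonalize $N$ at the point. The indices $j,j_2,\dots,j_l$ are distinct. So every term of either divergence is a bounded multiple of a product of at most $l$ eigenvalues with distinct indices.
\end{proof}

\subsection{Two Known Theorems}

A function is \emph{punctually second-order differentiable} at $x_0$ if it differs from a polynomial of degree at most two by $o(|x-x_0|^2)$.

\begin{theorem}[{\cite[Theorem 5.1]{Wu}}]\label{wusavin}
If a viscosity solution of \eqref{eq} is punctually second-order differentiable at $x_0$, then it is $C^{2,\gamma}$ near $x_0$ for some $\gamma>0$.
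\end{theorem}

This theorem holds for every $k$ and $g$. By Schauder theory, its conclusion implies $x_0\notin S$. We also need the following special case of a theorem of Guan.

\begin{theorem}[{\cite[Theorem 1.1]{Guan}}]\label{guan}
Let $(\overline B,h)$ be a compact Riemannian manifold with smooth boundary, $\chi$ a smooth symmetric $2$-tensor, and $0<\psi\in C^\infty(\overline B)$. Take eigenvalues relative to $h$. Suppose $u\in C^\infty(\overline B)$ satisfies $\nabla_h^2u+\chi\in\Gk$ and $\sigma_k(\nabla_h^2u+\chi)\ge\psi$ on $\overline B$. Then there is $v\in C^\infty(\overline B)$ with
\[
\nabla_h^2v+\chi\in\Gk,\quad\sigma_k(\nabla_h^2v+\chi)=\psi\quad\text{on }\overline B,\qquad v=u\quad\text{on }\partial B .
\]
\end{theorem}

\section{Lipschitz Estimates on Riemannian Manifolds}\label{seclip}

For a continuous function $b=b(p)\ge0$ on $\R^n$, let $\mathcal V(b)$ be the class of continuous functions $v$ such that, for $\varphi\in C^2$,
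\begin{align*}
E\,D^2\varphi\,E+b(D\varphi)I&\in\Gkc&&\text{wherever $\varphi$ touches $v$ from above,}\\
E\,D^2\varphi\,E-b(D\varphi)I&\notin\Gk&&\text{wherever $\varphi$ touches $v$ from below.}
\end{align*}
Both conditions are closed, so they also hold for the closed semijets of $v$. Since $|Q(x,p)|\le C(1+|p|^2)$ and $f$ is bounded, \eqref{superadd} shows that
\begin{equation}\label{inclass}
w\in\mathcal V\bigl(K(1+|p|^2)\bigr)\quad\text{for some }K.
\end{equation}

The next proof uses the method of Ishii and Lions \cite{IL}. In place of uniform ellipticity, it uses the invariance of $\Gk$ under a suitably tilted reflection. For the Euclidean $k$-Hessian equation with bounded right-hand side, compare \cite{He}.

\begin{proposition}\label{lip}
Let $E$ be a field of positive definite matrices on $\overline B_1$ with $|E|+|E^{-1}|+\Lip E\le\Lambda$. There are $\epsilon_0,L>0$, depending only on $n$ and $\Lambda$, with the following property. If $v\in C(\overline B_1)\cap\mathcal V(1+\epsilon_0|p|^2)$ and $\osc v\le\frac16$, then $\Lip(v;B_{1/2})\le L$.
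\end{proposition}

\begin{proof}
Constants in this proof depend only on $n$ and $\Lambda$. Let $L\ge2$ and
\[
\omega(s)=Ls-\tfrac23(Ls)^{3/2},\qquad0\le s\le\tfrac1{4L},
\]
so that $\omega(\frac1{4L})=\frac16$. Fix $x_0\in B_{1/2}$. It suffices to show that
\[
v(x)-v(y)-\omega(|x-y|)-3|x-x_0|^2\le0\quad\text{for }x,y\in\overline B_1,\ |x-y|\le\tfrac1{4L}.
\]
Suppose the left side has a positive maximum, attained at $(x,y)$. Then $|x-x_0|<\frac14$ and $s:=|x-y|\in(0,\frac1{4L})$, so the maximum is interior. Put $t=Ls$ and $\hat e=(x-y)/s$. Then $0<\omega'(s)\le L$ and $\omega''(s)=-L^2/(2\sqrt t)$. The Hessian of $\omega(|\cdot|)$ at $x-y$ is
\[
Z=\omega''(s)\,\hat e\otimes\hat e+\frac{\omega'(s)}s(I-\hat e\otimes\hat e).
\]

\noindent\textbf{Step 1.} By \cite[Theorem 3.2]{CIL} there are $(p_1,X)\in\overline J^{2,+}v(x)$ and $(p_2,Y)\in\overline J^{2,-}v(y)$ with $|p_i|\le2L$ and
\begin{equation}\label{sums}
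X(\xi,\xi)-Y(\zeta,\zeta)\le Z(\xi-\zeta,\xi-\zeta)+7(|\xi|^2+|\zeta|^2)\qquad(\xi,\zeta\in\R^n).
\end{equation}
Put $\tilde X=E(x)XE(x)$, $\tilde Y=E(y)YE(y)$ and $b_0=1+4\epsilon_0L^2$. Then $\tilde X+b_0I\in\Gkc$ and $\tilde Y-b_0I\notin\Gk$. By separation there is a symmetric $P\ne0$ with $P:(\tilde Y-b_0I)\le0$ and $P:N\ge0$ for all $N\in\Gkc$. In particular $P\ge0$, and we normalize $\tr P=1$. By the invariance of the cone,
\begin{equation}\label{lower}
P:(O^T\tilde XO-\tilde Y)\ge-2b_0\qquad\text{for every orthogonal matrix }O.
\end{equation}

\noindent\textbf{Step 2.} We choose $O$. Let $e$ be the unit vector with $E(y)e=a\hat e$ and $a>0$; then $a\ge1/\Lambda$. Let $\xi_0$ be a unit eigenvector of $P$ with eigenvalue at least $1/n$ and with $\xi_0\cdot e\ge0$. For $\theta\in(0,1]$ put
\[
\nu=\frac{e+\theta\xi_0}{|e+\theta\xi_0|},\qquad O=I-2\nu\otimes\nu .
\]
Then $|\nu-e|\le2\theta$ and $P(\nu,\nu)\ge\theta^2/(4n)$. For a unit vector $\xi$,
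\[
z:=E(x)O\xi-E(y)\xi=-2a(\nu\cdot\xi)\hat e+z',\qquad|z'|\le C(\theta|\nu\cdot\xi|+s).
\]
We have $(z\cdot\hat e)^2\ge2a^2(\nu\cdot\xi)^2-|z'|^2$. Both $|\omega''(s)|$ and $\omega'(s)/s$ are at most $L^2/t$. Hence
\[
Z(z,z)\le-\frac{L^2(\nu\cdot\xi)^2}{\Lambda^2\sqrt t}+\frac{2L^2}t|z'|^2
\le-\frac{L^2(\nu\cdot\xi)^2}{\sqrt t}\Bigl(\frac1{\Lambda^2}-\frac{C\theta^2}{\sqrt t}\Bigr)+Ct .
\]
Take $\theta^2=c\sqrt t$, with $c$ so small that the bracket is at least $1/(2\Lambda^2)$. Apply \eqref{sums} to the pair $E(x)O\xi$, $E(y)\xi$, and sum over an orthonormal eigenbasis of $P$ with the eigenvalues as weights. This gives
\[
P:(O^T\tilde XO-\tilde Y)\le-\frac{L^2P(\nu,\nu)}{2\Lambda^2\sqrt t}+C\le-c'L^2+C .
\]
With \eqref{lower} we get $c'L^2\le C+8\epsilon_0L^2$. This is false for $\epsilon_0=c'/16$ and $L$ large.
\end{proof}

\begin{corollary}\label{lipscaled}
For each $K\geq1$ there are $\delta,C>0$ such that the following holds. If $v\in C(\overline B_r(x))\cap\mathcal V(K(1+|p|^2))$ and $r+\osc v\le\delta$, then
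\[
\Lip(v;B_{r/2}(x))\le C\bigl(r^{-1}\osc_{B_r(x)}v+r\bigr).
\]
In particular $w$ is locally Lipschitz, and hence so is $f$.
\end{corollary}

\begin{proof}
Let $a=6\osc v+Kr^2$. The function $y\mapsto v(x+ry)/a$ lies in $\mathcal V(1+Ka|p|^2)$ for the coefficients $E(x+ry)$. Proposition \ref{lip} applies once $Ka\le\epsilon_0$. The last assertion follows from \eqref{inclass} and the continuity of $w$.
\end{proof}

We next pass from the viscosity inequality to an inequality for measures.

\begin{lemma}\label{measure}
In any coordinate chart, $D^2w$ is a matrix-valued Radon measure. Put $W[w]=D^2w+Q(x,Dw)\,dx$ and $\mu=E\,W[w]\,E$. If $\eta\ge0$ is continuous with compact support and $\int\eta\,dx=1$, then
\begin{equation}\label{jensen}
\int\eta\,d\mu\in\Gk,\qquad F\Bigl(\int\eta\,d\mu\Bigr)\ge\int\eta f^{1/k}\,dx .
\end{equation}
\end{lemma}

\begin{proof}
We work in a relatively compact part of the chart. Let $w^\epsilon(x)=\sup_y\{w(y)-|x-y|^2/(2\epsilon)\}$, with $y$ ranging over a slightly larger compact set. These functions are semiconvex and uniformly Lipschitz, and they converge uniformly to $w$. The supremum is attained at some $y$ with $|x-y|\le C\epsilon$. At almost every $x$, the function $w^\epsilon$ is twice differentiable, and its first two derivatives there form a superjet of $w$ at $y$.

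Consider $\mu_\epsilon=E\,(D^2w^\epsilon+Q(x,Dw^\epsilon)dx)\,E$. Its singular part is positive semidefinite. By the subsolution property at $y$, its density $N_\epsilon$ satisfies, almost everywhere,
\begin{equation}\label{approxcone}
|N_\epsilon-N_\epsilon'|\le C\epsilon(1+|N_\epsilon|)\quad\text{for some }N_\epsilon'\in\Gk\text{ with }F(N_\epsilon')\ge f^{1/k}-C\epsilon .
\end{equation}
By \eqref{trace}, $|\mu_\epsilon|\le2\tr\mu_\epsilon+dx$ for small $\epsilon$. Since $\tr\mu_\epsilon=g^{ij}\partial_{ij}w^\epsilon+O(1)\,dx$, one integration by parts bounds the local mass of $\mu_\epsilon$ uniformly in $\epsilon$. Thus $Dw^\epsilon$ is bounded in $BV_{\rm loc}$. It follows that $D^2w$ is a measure, that $Dw^\epsilon\to Dw$ in $L^1_{\rm loc}$, and that $\mu_\epsilon\rightharpoonup\mu$.

Let $X=\int\eta\,d\mu$ and $\tau=\int\eta f^{1/k}dx$. Choose $a\in\R$ with $X+aI\in\Gk$ and $F(X+aI)=\tau$, and let $P=DF(X+aI)>0$. By \eqref{garding}, $P:N\ge F(N)$ for $N\in\Gk$. Integrating \eqref{approxcone} and letting $\epsilon\to0$, we find $P:X\ge\tau$. On the other hand, $P:X=\tau-a\tr P$ by homogeneity. So $a\le0$, which gives \eqref{jensen}.
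\end{proof}

By \eqref{trace} and \eqref{jensen}, $|\mu|\le\tr\mu$. Testing against a cutoff function for the second bound, we deduce
\begin{equation}\label{mass}
|D^2w|\le Cg^{ij}\partial_{ij}w+C\,dx,\qquad|D^2w|(B_r(x))\le Cr^{n-1}.
\end{equation}
In the fixed chart, we measure the oscillation of the gradient by
\[
J(x,r)=r+\operatorname*{ess\,sup}_{y,z\in B_r(x)}|Dw(y)-Dw(z)| .
\]
Note that $J\le C$, and that $J(y,s)\le J(x,r)$ when $B_s(y)\subset B_r(x)$.

\begin{lemma}\label{oscillation}
$J(x,r/2)\le C\bigl(r^{1-n}|D^2w|(B_r(x))+r\bigr)$.
\end{lemma}

\begin{proof}
Subtract an affine function from $w$ to get $v$ such that $v$ and $Dv$ have mean zero on $B_r(x)$. The slope of the affine function is bounded, so $v$ satisfies \eqref{inclass} with a larger $K$, and $\osc_{B_r(x)}v\le Cr$. Two applications of the Poincar\'e inequality give $\int_{B_r(x)}|v|\le Cr^2|D^2w|(B_r(x))$.

Put $d_y=r-|y-x|$ and $V=\sup_{y\in B_r(x)}d_y^n|v(y)|$. Corollary \ref{lipscaled} on $B_{d_y/2}(y)$ gives
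\begin{equation}\label{interp}
\Lip(v;B_{d_y/4}(y))\le C(Vd_y^{-n-1}+r).
\end{equation}
Comparing $v(y)$ with its mean over $B_{\delta d_y}(y)$, where $\delta\le\frac14$, we obtain
\[
V\le C\delta^{-n}\int_{B_r(x)}|v|+C\delta(V+r^{n+2}).
\]
For a small fixed $\delta$ this yields $V\le Cr^2|D^2w|(B_r(x))+Cr^{n+2}$. Now use \eqref{interp} for $y\in B_{r/2}(x)$.
\end{proof}

\begin{lemma}\label{alexandrov}
Suppose $|W[w]-P\,dx|(B_r(x_0))=o(r^n)$ for some matrix $P$. Then $w$ is punctually second-order differentiable at $x_0$. In particular this is so at almost every point.
\end{lemma}

\begin{proof}
We have $|D^2w|(B_r(x_0))=O(r^n)$, so $J(x_0,r)=O(r)$ by Lemma \ref{oscillation}. Here the constants may depend on $x_0$. Hence there is $p_0$ with $|Dw(x)-p_0|=O(|x-x_0|)$ for almost every $x$ near $x_0$. With $H=P-Q(x_0,p_0)$ we get $|D^2w-H\,dx|(B_r(x_0))=o(r^n)$. The functions
\[
v_r(y)=r^{-2}\bigl(w(x_0+ry)-w(x_0)-r\,p_0\cdot y\bigr)-\tfrac12H(y,y)
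\]
are uniformly Lipschitz on $B_1$ and uniformly $O(|y|^2)$, and $|D^2v_r|(B_1)\to0$. Any uniform limit as $r\to0$ is affine and $O(|y|^2)$, hence zero. Therefore $v_r\to0$ uniformly. The last assertion follows from the differentiation theorem for measures.
\end{proof}

Together with Theorem \ref{wusavin}, this already shows that $S$ has measure zero for all $k$ and $g$.

\section{Mollification and Local Regularity}\label{seclocal}

Fix a radial $\phi\in C^\infty(\R^n)$ that is positive in the open unit ball, zero outside it, and has integral one. Put $\phi_r=r^{-n}\phi(\cdot/r)$. We use the Riemannian convolution of Greene and Wu \cite{GW},
\[
w_r(x)=\int_{T_xM}w(\exp_x\xi)\,\phi_r(\xi)\,d\xi ,
\]
which is a smooth function of $x$.

Let $\xi$ denote normal coordinates at $x$. By \eqref{normalize},
\begin{equation}\label{balls}
B_{r/2}(x)\subset\{|\xi|<r\}\subset B_r(x).
\end{equation}
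The transition maps between these coordinates and the fixed chart have uniformly bounded derivatives. Let $\mu$ be the measure of Lemma \ref{measure} in the coordinates $\xi$, and define a symmetric $2$-tensor at $x$ by
\[
\Wb_r(x)=\int\phi_r\,d\mu .
\]
By \eqref{jensen},
\begin{equation}\label{average}
\Wb_r(x)\in\Gk,\qquad F(\Wb_r(x))\ge f^{1/k}(x)-Cr .
\end{equation}
The \emph{excess} is
\[
\varepsilon(x,r)=\max\bigl\{F(\Wb_r(x))-f^{1/k}(x),\,0\bigr\}.
\]
The main result of this section is the following criterion.

\begin{proposition}\label{criterion}
Let $x_0\in B_1$, $0<a\le1$ and $\rho_j=2^{-j}$. Suppose that for every large $j$ there is $x_j\in B_{\rho_j/8}(x_0)$ with $\varepsilon(x_j,\rho_j)\le\rho_j^a$. Then $x_0\notin S$.
\end{proposition}

\begin{proof}
\noindent\textbf{Step 1.} Fix a large $j$, write $\rho=\rho_j$, and use normal coordinates at $x_j$. Let $\underline f$ be the minimum of $f$ on $\{|\xi|\le2\rho\}$. Write $\Wb_\rho(x_j)=(1+\theta)P$, where $P\in\Gk$ and $\sigma_k(P)=\underline f$. By \eqref{jensen} and the hypothesis, $0\le\theta\le C\rho^a$.

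For $\delta<\rho$ let $N_\delta=\mu*\phi_\delta$ be the Euclidean convolution. By \eqref{jensen}, $N_\delta\in\Gk$ and $\sigma_k(N_\delta)\ge\underline f$ on $\{|\xi|\le\rho\}$. So Lemma \ref{strict} applies to $P$ and $N_\delta(\xi)$, with
\[
\theta_\delta(\xi)=\frac{T_{k-1}(P):N_\delta(\xi)}{k\sigma_k(P)}-1\ge0 .
\]
As $\delta\to0$ we have $\int\phi_\rho N_\delta\,d\xi\to(1+\theta)P$, and hence $\int\phi_\rho\theta_\delta\,d\xi\to\theta$. The Cauchy--Schwarz inequality and the lower semicontinuity of total variation give
\[
\int\phi_\rho\,d|\mu-P\,d\xi|\le(2\sqrt{k\theta}+k\theta)\tr P\le C\rho^{a/2}|P| .
\]

\noindent\textbf{Step 2.} We have $\phi_\rho\ge c\rho^{-n}$ on $\{|\xi|<\rho/2\}$, and this set contains $B_{\rho/8}(x_0)$ by \eqref{balls}. The distribution $W[w]$ is a tensor. In passing from $\mu$ to its components in the fixed chart, $P\,d\xi$ becomes $\Xi^TP\,\Xi\,dx$, where $\Xi=E^{-1}\partial\xi/\partial x$. This matrix function is uniformly Lipschitz, and it is uniformly bounded together with its inverse. With $P_j=\Xi(x_j)^TP\,\Xi(x_j)$ we obtain, in the fixed chart,
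\begin{equation}\label{campanato}
|W[w]-P_j\,dx|\bigl(B_{\rho_j/8}(x_0)\bigr)\le C\rho_j^{\,n+a/2}|P_j| .
\end{equation}
Using this for $j$ and $j+1$ gives $|P_{j+1}-P_j|\le C\rho_j^{a/2}(|P_j|+|P_{j+1}|)$. Since $\sum\rho_j^{a/2}<\infty$, the sequence $P_j$ is bounded, and then it converges to some $P_\infty$. By \eqref{campanato}, $|W[w]-P_\infty dx|(B_r(x_0))=o(r^n)$. Lemma \ref{alexandrov} and Theorem \ref{wusavin} finish the proof.
\end{proof}

To estimate the excess, we relate $\Wb_r$ to the smooth function $w_r$.

\begin{lemma}\label{mollify}
There are constants $C_0$ and $C$ such that:
\begin{enumerate}
\item[(i)] $|Dw_r(x)-Dw(y)|\le CJ(x,r)$ for almost every $y\in B_r(x)$;
\item[(ii)] $|W[w_r](x)-\Wb_r(x)|\le C(J(x,r)^2+r)$;
\item[(iii)] $C^{-1}rJ(x,r/8)\le w_r(x)-w(x)+C_0r^2\le CrJ(x,r)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use normal coordinates at $x$. Then $E(z)=I+O(|z|^2)$, the bounds \eqref{mass} hold with uniform constants, and the oscillation of $Dw$ on $\{|\xi|<r\}$ is at most $CJ(x,r)$. For $z$ near $0$,
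\[
w_r(z)=\int w(\tau(z,\xi))\,\phi_r(\xi)\,d\xi,\qquad\tau(z,\xi)=\exp_z(E(z)\xi).
\]
We have $\tau(z,\xi)=z+E(z)\xi+O(|\xi|^2)$, and the $z$-derivatives of the remainder are also $O(|\xi|^2)$. Hence
\[
\tau(0,\xi)=\xi,\qquad D_z\tau(0,\xi)=I+O(|\xi|^2),\qquad D_z^2\tau(0,\xi)=O(|\xi|).
\]
Apply the chain rule, first to smooth approximations of $w$. With \eqref{mass} this gives
\[
Dw_r(0)=\int\phi_r\,Dw\,d\xi+O(r^2),\qquad D^2w_r(0)=\int\phi_r\,d(D^2w)+O(r).
\]
The first formula implies (i). Using \eqref{mass} again,
\[
\Wb_r(x)=\int\phi_r\,d(D^2w)+\int\phi_r\,Q(0,Dw)\,d\xi+O(r).
\]
Since $Q(0,\cdot)$ is a quadratic polynomial, the second integral equals $Q(0,\int\phi_rDw)+O(J(x,r)^2)$. This proves (ii).

The upper bound in (iii) holds because linear functions have zero mean against $\phi_r$. For the lower bound, let $\Delta_0$ be the flat Laplacian in $\xi$. The formula for spherical means gives
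\[
w_r(0)-w(0)=\frac1{|\mathbb S^{n-1}|}\int_0^rt^{1-n}\,\Delta_0w(\{|\xi|<t\})\Bigl(\int_{|\zeta|>t}\phi_r(\zeta)\,d\zeta\Bigr)dt .
\]
If $r_*$ is small, \eqref{mass} gives $\Delta_0w\ge c|D^2w|-C\,d\xi$ on $\{|\xi|<r_*\}$. Keeping only $t\in(r/2,3r/4)$ in the positive term, we find
\[
w_r(0)-w(0)\ge cr^{2-n}|D^2w|(\{|\xi|<r/2\})-Cr^2 .
\]
By \eqref{balls}, the right side is at least $cr^{2-n}|D^2w|(B_{r/4}(x))-Cr^2$, computed in the fixed chart and with new constants. Lemma \ref{oscillation} completes the proof.
\end{proof}

By \eqref{superadd}, \eqref{average} and (ii), there is $C_1\ge1$ such that whenever $t\ge C_1(J(x,r)^2+r)$ we have, at $x$,
\begin{equation}\label{admissible}
W[w_r]+tg\in\Gk,\qquad F(W[w_r]+tg)\ge f^{1/k}+\varepsilon(x,r).
\end{equation}
In particular, $\nabla^2w_r+K_0g\in\Gk$ for a constant $K_0$. Put
\[
\Sigma_r=\sum_{j=0}^{k-1}\sigma_j(\nabla^2w_r+K_0g).
\]
Lemma \ref{minors} and \eqref{superadd} show that
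\begin{equation}\label{dominate}
\Pi_{k-1}(N)\le C(K)\,\Sigma_r\qquad\text{if }N\in\Gk\text{ and }|N-\nabla^2w_r|\le K .
\end{equation}
The following is a Riemannian form of the local bound for Hessian measures \cite{TW}.

\begin{lemma}\label{cln}
$\int_{B_3}\Sigma_r\,dx\le C$.
\end{lemma}

\begin{proof}
Let $N=\nabla^2w_r+K_0g$, let $1\le j\le k-1$, and let $\eta$ be a cutoff function in $B_4$. By Lemma \ref{div}(a),
\begin{align*}
j\int\eta\,\sigma_j(N)\,dv_g&=\int\bigl(K_0\eta\tr T_{j-1}(N)-\nabla_a(\eta T_{j-1}(N)^{ab})\nabla_bw_r\bigr)dv_g\\
&\le C(\eta)\int_{\supp\eta}\Pi_{j-1}(N)\,dv_g .
\end{align*}
Now use Lemma \ref{minors} and induction on $j$, on a decreasing sequence of balls between $B_4$ and $B_3$.
\end{proof}

\section{The Dimension of the Singular Set}\label{secdim}

We first turn the supersolution property into an integral inequality. It says that a very fine mollification solves the equation in $L^1$, up to the square of the oscillation of $Dw$. Fix $C_2=C_1+9\Lip(f^{1/k};B_5)$.

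\begin{lemma}\label{base}
Let $K\geq 1$, and let $d>0$ be small depending on $K$. Put $u=w_{d^3}$ and $h=g_u$. Suppose that $x_0\in B_2$ and
\[
C_2\bigl(J(x_0,5d)^2+d\bigr)\le\kappa\le K .
\]
Then $N=W[u]+\kappa h$ satisfies $N\in\Gk$ and $\sigma_k(N)\ge f$ on $\overline B_{4d}(x_0)$, and
\[
\int_{B_d(x_0)}(\sigma_k(N)-f)\,dx\le C(K)\,\kappa\int_{B_{2d}(x_0)}\Sigma_{d^3}\,dx .
\]
\end{lemma}

\begin{proof}
Since $w\ge0$ we have $h\ge g$, and the first assertion follows from \eqref{admissible}. Write $B=B_{4d}(x_0)$ and $J=J(x_0,5d)$, so that $J^2\le\kappa$ and $d\le\kappa$. Constants below may depend on $K$.

\noindent\textbf{Step 1.} We construct a smooth comparison function. Let $p_0$ be the mean of $Dw$ on $B_{5d}(x_0)$, and put $\ell(x)=p_0\cdot(x-x_0)$ and $\tilde g=g_\ell$. Then $w-\ell$ is $J$-Lipschitz on $B_{5d}(x_0)$, and $|Du-p_0|\le CJ$ on $\overline B$ by Lemma \ref{mollify}(i). Define
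\[
\tilde N[v]=\nabla_{\tilde g}^2v+\chi,\qquad\chi=W[\ell]-\nabla_{\tilde g}^2\ell+C_3\kappa g .
\]
The derivatives of $\tilde g$ and $\chi$ are uniformly bounded. By \eqref{conf},
\begin{equation}\label{freeze}
\tilde N[v]=W[v]+C_3\kappa g+O(|Dv-p_0|^2).
\end{equation}
Fix $C_3$ so large that $\tilde N[u]\ge N$ on $\overline B$, and let $\underline f=\min_{\overline B}f$. We apply Theorem \ref{guan} with the metric $\tilde g$, the right-hand side $e^{-2k\ell}\underline f$ and the subsolution $u$. It gives $v\in C^\infty(\overline B)$ with
\[
\tilde N[v]\in\Gk,\quad\sigma_k(\tilde N[v])=\underline f\quad\text{on }\overline B,\qquad v=u\quad\text{on }\partial B .
\]

\noindent\textbf{Step 2.} We claim that
\begin{equation}\label{close}
0\le v-u\le C\kappa d^2\quad\text{in }B,\qquad|Dv|\le C\quad\text{in }B_{2d}(x_0).
\end{equation}
The classical comparison principle gives $v\ge u$. Let $\varphi=v+C_4\kappa(|x-x_0|^2-16d^2)$, and suppose that $\varphi-w$ attains its maximum over $\overline B$ at an interior point $y$. Then $\varphi$ minus a constant touches $w$ from below at $y$, and so $|D\varphi(y)-p_0|\le J$. For small $d$ we have $\nabla_{\tilde g}^2|x-x_0|^2\ge g/4$ in $B$. If $C_4$ is large, \eqref{freeze} gives $W[\varphi]\ge\tilde N[v]+\kappa g$ at $y$. Hence $W[\varphi](y)\in\Gk$ and
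\[
F(W[\varphi](y))\ge\underline f^{1/k}+\kappa>f^{1/k}(y),
\]
where the last step uses $\kappa\ge C_2d$. This contradicts the supersolution property. Therefore $\varphi-w\le\max_{\partial B}(u-w)$. Since $|u-w|\le Cd^3\le C\kappa d^2$, the first part of \eqref{close} follows.

In particular $\osc_Bv\le Cd$. The equation for $v$ shows that $v\in\mathcal V(C(1+|p|^2))$. Corollary \ref{lipscaled} now gives the gradient bound.

\noindent\textbf{Step 3.} Let $N_t=\tilde N[u+t(v-u)]\in\Gk$ for $0\le t\le1$. A tilde marks quantities computed with $\tilde g$. Let $\eta$ be a cutoff function supported in $B_{2d}(x_0)$, with $|D^i\eta|\le Cd^{-i}$ for $i\le2$. For $1\le j\le k$, Lemma \ref{div}(a) and \eqref{close} give
\begin{equation}\label{variation}
\begin{split}
\Bigl|\frac d{dt}\int\eta\,\tilde\sigma_j(N_t)\,dv_{\tilde g}\Bigr|
&=\Bigl|\int(v-u)\,\tilde\nabla_b\tilde\nabla_a\bigl(\eta\,\tilde T_{j-1}(N_t)^{ab}\bigr)\,dv_{\tilde g}\Bigr|\\
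&\le C\kappa\int_{\supp\eta}\Pi_{j-1}(N_t)\,dx .
\end{split}
\end{equation}
Use this for $j=1,\dots,k-1$ in turn, on a decreasing sequence of balls between $B_{2d}(x_0)$ and $B_{3d/2}(x_0)$. With Lemma \ref{minors} and \eqref{dominate} we get
\[
\sup_t\int_{B_{3d/2}(x_0)}\Pi_{k-1}(N_t)\,dx\le C\int_{B_{2d}(x_0)}\Pi_{k-1}(N_0)\,dx\le C\int_{B_{2d}(x_0)}\Sigma_{d^3}\,dx .
\]
Finally take $j=k$ in \eqref{variation}, with $\eta\ge0$ supported in $B_{3d/2}(x_0)$ and equal to $1$ on $B_d(x_0)$. Integrating in $t$,
\[
\int\eta\,(\sigma_k(N_0)-\underline f)\,e^{(n-2k)\ell}\,dv_g\le C\kappa\int_{B_{2d}(x_0)}\Sigma_{d^3}\,dx .
\]
Since $\sigma_k(N_0)-\underline f\ge\sigma_k(N)-f\ge0$, the lemma follows.
\end{proof}

We come to the main estimate. For $0<\alpha\le\frac12$ and $0<s<r_*$, let
\[
G(\alpha,s)=\{x\in B_{1/2}:\ J(x,r)\le r^\alpha\text{ for all }0<r\le s\}.
\]

\begin{proposition}\label{integral}
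Let $m\ge2$ be an integer, and let $G_\rho$ be the $\rho$-neighborhood of $G(\alpha,s)$. For all sufficiently small $\rho$,
\[
\int_{G_\rho}\varepsilon(x,\rho)\,dx\le C\rho^{2\alpha(1-1/m)},
\]
with $C$ independent of $\rho$.
\end{proposition}

\begin{proof}
Constants may now depend on $m$. Put
\[
q=\rho^{-1/m},\qquad r_i=q^{-i}\quad(0\le i\le m),
\]
so that $r_0=1$ and $r_m=\rho$. We assume that $\rho$ is so small that $q\ge40$, $2r_1\le s$ and $5r_1<r_*$. Let
\[
u=w_{\rho^3},\qquad h=g_u,\qquad\Sigma=\Sigma_{\rho^3},\qquad d\nu=e^{(n-2k)u}dv_g .
\]
The measure $\nu$ is comparable to $dx$.

\noindent\textbf{Step 1.} We construct the nested domains. For $1\le i\le m$ define the smooth functions
\[
\psi_i=w_{r_i}-u+(C_0+1)r_i^2 .
\]
For small $\rho$ we have $|u-w|\le C\rho^3\le r_i^2$. So Lemma \ref{mollify}(iii) gives
\begin{equation}\label{psi}
0<C^{-1}r_iJ(x,r_i/8)\le\psi_i(x)\le Cr_iJ(x,r_i).
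\end{equation}
On $G_\rho$ we have $J(x,r_i)\le(2r_i)^\alpha$, and hence $\psi_i\le Cr_i^{1+\alpha}$. We can therefore fix $\gamma>0$, independent of $\rho$, such that the functions
\[
\Psi_i=|x|^2+\gamma\sum_{l=1}^ir_l^{-1-\alpha}\psi_l\qquad(0\le i\le m)
\]
are less than $2$ on $G_\rho$. Put $a_i=4-2i/m$ and $\Omega_i=\{x\in B_2:\Psi_i<a_i\}$. Then
\[
B_2=\Omega_0\supset\Omega_1\supset\dots\supset\Omega_m\supset G_\rho .
\]
From now on $0\le i\le m-1$. We have
\begin{equation}\label{Jbound}
J(x,5r_{i+1})\le Cr_i^\alpha\qquad\text{for }x\in\Omega_i .
\end{equation}
For $i=0$ this is the Lipschitz bound. For $i\ge1$ it follows from \eqref{psi}, because $\psi_i\le4\gamma^{-1}r_i^{1+\alpha}$ on $\Omega_i$ and $5r_{i+1}\le r_i/8$. By \eqref{psi}, \eqref{Jbound} and Lemma \ref{mollify}(i),
\begin{equation}\label{psibound}
0<\psi_{i+1}\le Cr_{i+1}r_i^\alpha,\qquad|D\psi_{i+1}|\le Cr_i^\alpha\qquad\text{on }\Omega_i .
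\end{equation}

\noindent\textbf{Step 2.} We define an elliptic operator on each $\Omega_i$. Since $2\alpha\le1$, \eqref{Jbound} allows us to fix $C_5\ge1$ such that
\[
\kappa_i:=C_5r_i^{2\alpha}\ge C_2\bigl(J(x,5r_{i+1})^2+r_{i+1}\bigr)\qquad\text{on }\Omega_i .
\]
Put
\[
N_i=W[u]+\kappa_ih,\qquad N_i'=W[w_{r_{i+1}}]+\kappa_ih .
\]
By \eqref{admissible}, on $\Omega_i$ both tensors lie in $\Gk$, and
\[
F(N_i)\ge f^{1/k},\qquad F(N_i')\ge f^{1/k}+\varepsilon(\cdot,r_{i+1}).
\]
Thus \eqref{garding} gives
\begin{equation}\label{ei}
e_i:=T_{k-1}(N_i):N_i'-kf\ge c\,\varepsilon(\cdot,r_{i+1})\ge0\qquad\text{on }\Omega_i .
\end{equation}
Apply Lemma \ref{base}, with $d=\rho$ and $K=C_5$, at the points of a maximal $\rho$-separated subset of $\Omega_i$. The balls of radius $\rho$ about these points cover $\Omega_i$, and the doubled balls have bounded overlap. Summing and using Lemma \ref{cln},
\begin{equation}\label{basesum}
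\int_{\Omega_i}(\sigma_k(N_i)-f)\,d\nu\le C\kappa_i .
\end{equation}
Let
\[
\mathcal L_i\varphi=T_{k-1}(N_i):\nabla_h^2\varphi .
\]
On $\Omega_i$ the coefficient $T_{k-1}(N_i)$ is positive definite, and it is bounded by $C\Sigma$ by \eqref{dominate}.

Let $l\le i$. By \eqref{conf} and \eqref{psibound}, $\nabla_h^2\psi_{l+1}=N_l'-N_l+O(\kappa_l)$ on $\Omega_l$. Since $N_l-N_i=(\kappa_l-\kappa_i)h$ and $0\le\kappa_l-\kappa_i\le\kappa_l$, we get
\[
\mathcal L_i\psi_{l+1}=T_{k-1}(N_i):N_l'-k\sigma_k(N_i)+O(\kappa_l\Sigma)\qquad\text{on }\Omega_i .
\]
For $l=i$ we use this as a lower bound. For $l<i$ we use it as an upper bound, together with \eqref{monotone} and $\sigma_k(N_i)\ge f$. On $\Omega_i$ this yields
\begin{align}
\mathcal L_i\psi_{i+1}&\ge e_i-k(\sigma_k(N_i)-f)-C\kappa_i\Sigma,\label{Llower}\\
\mathcal L_i\psi_{l+1}&\le e_l+C\kappa_l\Sigma\qquad(0\le l<i).\label{Lupper}
\end{align}

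\noindent\textbf{Step 3.} We prove a comparison inequality in the style of Bedford and Taylor \cite{BT}. The expression $\mathcal L_i\Phi\,d\nu$ equals $T_{k-1}(N_i)^{ab}\nabla_a\nabla_b\Phi\,dv_h$, with everything computed in the metric $h$. Integrate by parts twice, and use Lemma \ref{div}(b), \eqref{dominate} and Lemma \ref{cln}. This gives
\begin{equation}\label{invariant}
\Bigl|\int\mathcal L_i\Phi\,d\nu\Bigr|\le C\sup|\Phi|\qquad\text{for }\Phi\in C_c^\infty(\Omega_i).
\end{equation}
Let $\varphi\le5$ be smooth, and suppose $U=\{x\in\Omega_i:\varphi>0\}\Subset\Omega_i$. Choose a smooth convex function $\zeta_\delta$ on $\R$ with $\zeta_\delta=0$ on $(-\infty,0]$ and $\zeta_\delta'=1$ on $[\delta,\infty)$. By ellipticity, $\mathcal L_i(\zeta_\delta(\varphi))\ge\zeta_\delta'(\varphi)\mathcal L_i\varphi$ on $\Omega_i$. Apply \eqref{invariant} to $\zeta_\delta(\varphi)$ and let $\delta\to0$. We obtain
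\begin{equation}\label{BT}
\int_U\mathcal L_i\varphi\,d\nu\le C .
\end{equation}

\noindent\textbf{Step 4.} We estimate $I_i:=\int_{\Omega_{i+1}}e_i\,d\nu$ by induction on $i$. By \eqref{psibound} we can fix $C_6$ such that $H_i=C_6r_{i+1}r_i^\alpha$ satisfies $0<\psi_{i+1}/H_i\le1/m$ on $\Omega_i$. Take
\[
\varphi=a_{i+1}-\Psi_i+\psi_{i+1}/H_i .
\]
On $\Omega_i$ we have $\varphi\le5$, and
\[
\Omega_{i+1}\subset U\subset\{x\in B_2:\Psi_i<a_i-1/m\}\Subset\Omega_i .
\]
So \eqref{BT} applies and gives
\[
\int_U\mathcal L_i\psi_{i+1}\,d\nu\le H_i\Bigl(C+\int_U\mathcal L_i\Psi_i\,d\nu\Bigr).
\]
By \eqref{ei}, \eqref{basesum} and \eqref{Llower}, the left side is at least $I_i-C\kappa_i$. On the right we use $\mathcal L_i|x|^2\le C\Sigma$ and \eqref{Lupper}. For $l<i$ we have $U\subset\Omega_{l+1}$, and $e_l\ge0$ there. Therefore
\begin{equation}\label{recursion}
I_i\le Cr_i^{2\alpha}+Cq^{-1}r_i^{1+\alpha}\Bigl(1+\sum_{l=0}^{i-1}r_{l+1}^{-1-\alpha}\bigl(I_l+r_l^{2\alpha}\bigr)\Bigr).
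\end{equation}
We claim that $I_i\le Cr_i^{2\alpha}$. For $i=0$ this is immediate from \eqref{recursion}. Suppose it holds for all $l<i$. Then each term of the sum is at most
\[
Cr_{l+1}^{-1-\alpha}r_l^{2\alpha}=Cq^{2\alpha}r_{l+1}^{\alpha-1}\le Cq^{2\alpha}r_i^{\alpha-1}.
\]
Hence $I_i\le C(1+q^{2\alpha-1})r_i^{2\alpha}\le Cr_i^{2\alpha}$. The constant grows at each step, but there are only $m$ steps.

Finally take $i=m-1$. Since $G_\rho\subset\Omega_m$, $r_m=\rho$ and $r_{m-1}=\rho^{1-1/m}$, the proposition follows from \eqref{ei}.
\end{proof}

\begin{corollary}\label{dimG}
$\dimH\bigl(S\cap G(\alpha,s)\bigr)\le n-2\alpha$.
\end{corollary}

\begin{proof}
Fix $m\ge2$ and $a\in(0,1]$, and let $\rho_j=2^{-j}$. Let $Z_j$ be the set of $x_0\in G(\alpha,s)$ such that $\varepsilon(\cdot,\rho_j)>\rho_j^a$ throughout $B_{\rho_j/8}(x_0)$. By Proposition \ref{criterion}, each point of $S\cap G(\alpha,s)$ lies in infinitely many $Z_j$.

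Choose a maximal $\rho_j/4$-separated subset of $Z_j$. The balls of radius $\rho_j/8$ about its points are disjoint and lie in $G_{\rho_j}$. By Proposition \ref{integral}, for large $j$ their number is at most $C\rho_j^{-t_0}$, where $t_0=n+a-2\alpha(1-1/m)$. The concentric balls of radius $\rho_j$ cover $Z_j$. For $t>t_0$ the series $\sum_j\rho_j^{t-t_0}$ converges, so $\mathcal H^t(S\cap G(\alpha,s))=0$. Now let $a\to0$ and $m\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Countably many of the balls $B_{1/2}$ cover $M$, so it suffices to work in one of them. By Corollary \ref{lipscaled} and Lemma \ref{measure}, $w$ is locally Lipschitz and $D^2w$ is a Radon measure. By the Vitali covering lemma, for $t,\delta>0$ the set
\[
Y(t,\delta)=\Bigl\{x\in B_{1/2}:\ \limsup_{r\to0}r^{-t}|D^2w|(B_r(x))>\delta\Bigr\}
\]
has finite $\mathcal H^t$ measure. If $x\in B_{1/2}$ lies in none of the sets $Y(n-1,1/j)$, then $J(x,r)\to0$ by Lemma \ref{oscillation}, and $w$ is differentiable at $x$. This proves (1).

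Let $G=\bigcup_{j>1/r_*}G(\frac13,\frac1j)$. By Corollary \ref{dimG}, $\dimH(S\cap G)\le n-\frac23$. If $x\in B_{1/2}\setminus G$, then $J(x,r)>r^{1/3}$ for arbitrarily small $r$. For such $r$, Lemma \ref{oscillation} gives $|D^2w|(B_{2r}(x))\ge cr^{n-2/3}$. Thus $B_{1/2}\setminus G\subset Y(n-\frac23,\delta)$ for some $\delta>0$, and this set also has dimension at most $n-\frac23$. This proves (2).
\end{proof}

\section{Equations of Krylov Type}\label{seckrylov}

For \eqref{krylov}, the role of Theorem \ref{wusavin} is played by the following result.

\begin{theorem}[{\cite[Theorem 6.6]{Wu}}]\label{wukrylov}
Let $w$ be a viscosity solution of \eqref{krylov} that is also a viscosity subsolution of $\sigma_{k-1}(\lambda)=c$, $\lambda\in\Gamma_{k-1}^+$, for some $c>0$. Then $w$ is smooth near each point at which it is punctually second-order differentiable.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{mainkrylov}]
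For $1\le j\le k$, the quotient $q_j=\sigma_j/\sigma_{j-1}$ is concave and homogeneous of degree one on $\Gamma_{j-1}^+$ \cite{HS}. Since $q_j(g)\ge1/n$, we have
\begin{equation}\label{quotient}
q_j(N+tg)\ge q_j(N)+t/n\qquad(N\in\Gamma_{j-1}^+,\ t\ge0).
\end{equation}
We work in a relatively compact chart, where $w$, $\beta$ and $\beta_l$ are bounded.

Suppose $\varphi$ touches $w$ from above. At the touching point, $W[\varphi]\in\Gamma_{k-1}^+$ and $q_k(W[\varphi])\ge-C$. By \eqref{quotient} and \eqref{superadd}, there is a constant $K$ such that
\begin{equation}\label{krylovsub}
W[\varphi]+Kg\in\Gk,\qquad\sigma_k(W[\varphi]+Kg)\ge1 .
\end{equation}
Suppose next that $\varphi$ touches $w$ from below and that $W[\varphi]-tg\in\Gk$ at the touching point, with $t\ge n$. By \eqref{quotient}, $q_j(W[\varphi])\ge t/n$ for all $j\le k$. Since $\sigma_l/\sigma_{k-1}=(q_{l+1}\cdots q_{k-1})^{-1}$, the left side of \eqref{krylov}, evaluated on $\varphi$, is at least $ct-C$. For large $t$ this contradicts the supersolution property.

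These two observations show that $w$ satisfies \eqref{inclass}. So $w$ is locally Lipschitz by Corollary \ref{lipscaled}. By \eqref{krylovsub}, the proof of Lemma \ref{measure} applies with $Q+Kg$ in place of $Q$ and $1$ in place of $f$. Hence $D^2w$ is a Radon measure. The proofs of Lemmas \ref{oscillation} and \ref{alexandrov} use nothing more about $w$. Therefore $w$ is punctually second-order differentiable almost everywhere, and Theorem \ref{wukrylov} gives the last assertion.
\end{proof}

\end{document}
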